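# Community Detection with Arbitrary Side Information: Optimal Accuracy under the Sparse and Contextual Block Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately two equally likely communities can be recovered from a stochastic block model of bounded average degree together with side information. Each node is observed through an arbitrary channel, and may also carry a Gaussian feature vector whose dimension is proportional to the number of nodes. For all parameter values, the best possible overlap is expressed through a scalar fixed-point equation, and it can be approached arbitrarily closely in polynomial time. In particular, the contextual stochastic block model has no gap between statistical and computational accuracy. Without features, local belief propagation is optimal for every informative channel, symmetric or not, and its excess error decays exponentially in the number of iterations. The results rest on a new inequality for combining binary-input channels.

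## I. Introduction

Saad and Nosratinia [1] asked when, and by how much, non-graphical observations help community detection. They studied *exact recovery*, in which every label must be correct. That question is now understood for general node attributes [2]–[4] and for Gaussian features [5]. When the average degree is bounded and the side information has fixed quality, a positive fraction of errors is unavoidable. The object of interest is then the best achievable *overlap* with the true labels. As noted in [1], work in this regime had analyzed belief propagation (BP) without matching converses, and only for very simple side information.

For side information that is independent across nodes, the optimality of local BP was conjectured for revealed labels by Kanade, Mossel and Schramm [6], and for noisy labels by Mossel and Xu [7]. After progress by Abbe *et al.* [8], Yu and Polyanskiy [9] proved it for all *symmetric* channels. Their argument builds on a channel comparison of Evans *et al.* [10]. That comparison is false for asymmetric channels (Remark 2), such as a keyword that only one community uses.

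High-dimensional side information is described by the contextual stochastic block model of Deshpande *et al.* [11]. Lu and Sen [12] located its threshold for beating random guessing, and Gong, Huang and Li [13] treat several graph layers. Mutual information formulas are available when the degrees diverge; see [14]. At bounded degree, Duranthon and Zdeborová [15] conjectured that message passing attains the Bayes-optimal accuracy. To our knowledge, neither the optimal accuracy nor its efficient attainability had been established.

This paper settles both problems in a single model. The restriction to two communities is essential: with four or more, BP with weak side information can have several fixed points [16].

## II. System Model and Contributions

The labels $x\in\{\pm1\}^n$ are independent and uniform. Given $x$, three independent objects are observed.

1. A graph $G$, containing each pair $ij$ independently with probability $\frac dn(1+\theta x_ix_j)$. Here $d>0$ and $|\theta|<1$.
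2. Independent outputs $y_i\sim W(\cdot\,|\,x_i)$ of an arbitrary channel $W$. We call $W$ *informative* if its two output laws differ.
3. An $n\times p$ feature matrix
$$F=\sqrt{\mu/n}\;xu^{\mathsf T}+Z .$$
Here $u\sim N(0,I_p)$ is hidden, $Z$ has independent standard Gaussian entries, $\mu\ge0$, and $p/n\to\rho\in(0,\infty)$.

The parameters $d,\theta,W,\mu,\rho$ are fixed and known. The overlap of an estimate $\hat x\in\{\pm1\}^n$ is $|\langle\hat x,x\rangle|/n$.

The answer is expressed on a Galton–Watson tree with Poisson($d$) offspring. The root label is uniform, and each child's label is its parent's label times an independent sign of mean $\theta$. Every node is observed through $W$ and through the Gaussian channel
$$N_\gamma:\ x\mapsto\gamma x+\sqrt\gamma\,z,\qquad z\sim N(0,1).$$
Let $m_k$ be the posterior mean of the root given the tree and the observations up to depth $k$. Let $\bar m_k$ be the posterior mean when the labels at depth $k$ are also disclosed. Put
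$$Q_k(\gamma)=\mathbb E m_k^2,\qquad \bar Q_k(\gamma)=\mathbb E\bar m_k^2,\qquad Q(\gamma)=\lim_k\bar Q_k(\gamma),\qquad A(\gamma)=\lim_k\mathbb E|\bar m_k| .$$
Both limits are decreasing, since $\bar m_k$ is a reverse martingale. Finally, define
$$\Gamma(q)=\frac{\rho\mu^2q}{1+\mu q},\qquad \gamma^*=\sup\{\gamma\ge0:\ \gamma\le\Gamma(Q(\gamma))\}.\tag{1}$$

We prove the following.

- On every tree, with arbitrary side channels, the influence of distant labels decays exponentially. The rate does not depend on the degrees (Theorem 1).
- When $\mu=0$, local BP is optimal for every informative $W$ (Theorem 2).
- For all parameters, no estimator has overlap above $A(\gamma^*)$ (Theorem 3).
- If $W$ is informative or $\mu>0$, overlap arbitrarily close to $A(\gamma^*)$ is achievable in polynomial time (Theorem 4). The limiting mutual information follows (Corollary 2).

**Remark 1.** The remaining case, with no side information at all, is covered by [9], [18]. We do not treat unequal community sizes. Our algorithm for features is a message-passing scheme, but it is not the particular iteration of [15].

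## III. Side Information on Trees

Represent the output $y$ of a binary-input channel $U$ by
$$\alpha=\frac{U(y|+)-U(y|-)}{U(y|+)+U(y|-)}\in[-1,1].$$
Let $\mathbb E_0$ denote expectation when each channel under discussion has its own independent uniform input. Then $\mathbb E_0\alpha=0$. The *strength* of $U$ is $s(U)=\mathbb E_0\alpha^2$.

If the input has mean $c$, the output has density $1+c\alpha$ with respect to $\mathbb E_0$, and the posterior mean is
$$c\oplus\alpha=\frac{c+\alpha}{1+c\alpha}.$$

Consider any finite tree with root $o$ and uniform root label. Each edge $e$ multiplies the label by an independent sign of mean $\theta_e$, where $|\theta_e|\le\bar\theta<1$. Each node $v$ is observed through its own channel $W_v$. Define $m_k$ and $\bar m_k$ as before.

**Theorem 1.**

*(a) Suppose $s(W_v)\ge h>0$ for all $v$, and put $\kappa=(1-\bar\theta)h$. Then*
$$\mathbb E(\bar m_k-m_k)^2\le\kappa^{-1}(1-\kappa/2)^k .$$

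*(b) Let the $W_v$ be arbitrary, and let every node also be observed through $N_\gamma$. If $q(\gamma)$ is the mean square of the root's posterior mean, then $q(\gamma)/\gamma$ is nonincreasing on $(0,\infty)$.*

*Proof.* We may assume $|\alpha|<1$ for all channels, including disclosures. Indeed, flipping each channel input with a probability tending to zero changes the joint law by a vanishing amount in total variation.

For $|c|<1$ define
$$I(c,U)=\mathbb E_0[\alpha\,(c\oplus\alpha)]=(1-c^2)\,\mathbb E_0\frac{\alpha^2}{1+c\alpha},\qquad \Psi(c,U)=\sqrt{1-c^2}\;I(c,U).$$
Observing $U$ reduces the mean square error by
$$\Delta(c,U)=\mathbb E(c\oplus\alpha-c)^2=(1-c^2)I(c,U).$$
Consequently,
$$(1-|c|)\,s(U)\le I(c,U)\le1,\qquad \Delta(c,U)\le\Psi(c,U).\tag{2}$$

Write $U\star V$ for conditionally independent observations of the same input through $U$ and $V$. The following lemma is the central inequality of the paper.

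**Lemma 1.** *Let $\alpha,\beta$ be the outputs of arbitrary channels $U,V$ whose common input has mean $c$. Then*
$$\mathbb E\,\Psi(c\oplus\beta,U)+\mathbb E\,\Psi(c\oplus\alpha,V)\le\Psi(c,U\star V),\tag{3}$$
$$\mathbb E\,\Psi(c\oplus\beta,U)+\tfrac12\Psi(c,V)\le\Psi(c,U\star V).\tag{4}$$

*Proof.* Let $m=c\oplus\alpha\oplus\beta$. For any channel, $I$ is half the difference between the expected posterior means under the inputs $+1$ and $-1$. The pair $(\alpha,\beta)$ has densities $(1\pm\alpha)(1\pm\beta)$ under these inputs, so
$$I(c,U\star V)=\mathbb E_0[\alpha m]+\mathbb E_0[\beta m].\tag{5}$$
For fixed $\beta$, the $\mathbb E_0$-average of $\alpha m$ over $\alpha$ is $I(c\oplus\beta,U)\ge0$. Moreover,
$$(1+c\beta)\sqrt{1-(c\oplus\beta)^2}=\sqrt{1-c^2}\sqrt{1-\beta^2}.$$
Therefore
$$\mathbb E\,\Psi(c\oplus\beta,U)=\sqrt{1-c^2}\;\mathbb E_0\Big[\sqrt{1-\beta^2}\;I(c\oplus\beta,U)\Big].\tag{6}$$
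This is at most $\sqrt{1-c^2}\,\mathbb E_0[\alpha m]$. Adding the corresponding bound for $V$ and using (5) proves (3).

For (4), insert into (6) the inequality
$$2\sqrt{1-\beta^2}\le(1+c\beta)+\frac{1-\beta^2}{1+c\beta}.$$
The first term contributes
$$\mathbb E_0[(1+c\beta)\alpha m]=I(c,U\star V)-\mathbb E_0[(1-c\alpha)\beta m]\le I(c,U\star V),$$
where the inequality follows by averaging over $\beta$ first. The second term contributes
$$\frac{\mathbb E\,\Delta(c\oplus\beta,U)}{1-c^2}=I(c,U\star V)-I(c,V),$$
because successive reductions of mean square error add. ∎

By induction, (3) extends to any number of channels. If $c_{-i}$ is the posterior mean given all outputs except the $i$th, then
$$\sum_{i=1}^L\mathbb E\,\Psi(c_{-i},U_i)\le\Psi(c,U_1\star\dots\star U_L).\tag{7}$$

We now apply this along the tree. Let $D_v$ be the channel from $x_v$ to all observations in the subtree of $v$, including those at $v$. Given the observations outside that subtree, let $c_v$ be the mean of $x_v$. Let $\tau_v$ be the coefficient of $x_v$ in the conditional mean of $x_o$ given those observations and $x_v$. Thus $c_o=0$, $\tau_o=1$, and $|c_v|\le\bar\theta$. Set
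$$\Phi_v=\mathbb E\big[\tau_v^2\,\Psi(c_v,D_v)\big].$$
In particular, $\Phi_o$ is the mean square of the root's posterior mean.

**Lemma 2.** *Let $w$ range over the children of $v$. If $s(W_v)\ge h$, then*
$$\sum_w\Phi_w\le(1-\kappa/2)\Phi_v.\tag{8}$$
*In the setting of part (b), let $\tilde c_v$ be the mean of $x_v$ given everything except its own Gaussian observation. Then*
$$\mathbb E\big[\tau_v^2\Psi(\tilde c_v,N_\gamma)\big]+\sum_w\Phi_w\le\Phi_v.\tag{9}$$

*Proof.* Let $e=vw$, and let $c$ be the mean of $x_v$ given the observations outside the subtree of $w$. The Markov property gives
$$c_w=\theta_ec,\qquad \tau_w=\tau_v\,\frac{\theta_e(1-c^2)}{1-\theta_e^2c^2}.$$
If $D_w$ has output $\alpha$, the induced channel $D'_w$ from $x_v$ has output $\theta_e\alpha$. Substitution yields
$$\tau_w^2\Psi(c_w,D_w)=\sqrt{\frac{1-c^2}{1-\theta_e^2c^2}}\;\tau_v^2\Psi(c,D'_w)\le\tau_v^2\Psi(c,D'_w).\tag{10}$$

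Condition on the observations outside the subtree of $v$. The channel $D_v$ combines the $D'_w$ with the observations at $v$. Hence (7) and (10) give (9).

For (8), apply (7) to the $D'_w$ conditionally on the output of $W_v$, and then apply (4) with $V=W_v$. This gives
$$\sum_w\Phi_w\le\Phi_v-\tfrac12\mathbb E\big[\tau_v^2\Psi(c_v,W_v)\big].$$
By (2), $\Psi(c_v,W_v)\ge\kappa\,\Psi(c_v,D_v)$. ∎

To prove (a), cut the tree at depth $k$. Disclose each label at that depth independently with probability $t$, and regard the disclosure as part of the node's channel. Let $f(t)$ be the resulting mean square at the root.

The derivative $f'(t)$ is the sum, over nodes $v$ at depth $k$, of the gain from disclosing $x_v$. This gain is at most $\mathbb E[\tau_v^2(1-c_v^2)]$, which is at most $\Phi_v/\kappa$ by (2). Iterating (8) gives
$$f'(t)\le\kappa^{-1}(1-\kappa/2)^k.$$
Since $\mathbb E(\bar m_k-m_k)^2=f(1)-f(0)$, part (a) follows.

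To prove (b), split $N_\gamma$ into $L$ independent copies of $N_{\gamma/L}$. By (7) and (2),
$$\Psi(c,N_\gamma)\ge L\big[\Delta(c,N_\gamma)-\Delta(c,N_{\gamma-\gamma/L})\big].$$
The function $\Delta(c,N_\gamma)$ is differentiable in $\gamma$, with derivative equal to the mean squared posterior variance [25]. Letting $L\to\infty$ gives $\Psi(c,N_\gamma)\ge\gamma\,\partial_\gamma\Delta(c,N_\gamma)$. Differentiating $q$ one node at a time, we obtain
$$\gamma q'(\gamma)=\sum_v\mathbb E\big[\tau_v^2\,\gamma\,\partial_\gamma\Delta(c,N_\gamma)\big|_{c=\tilde c_v}\big]\le\sum_v\mathbb E\big[\tau_v^2\Psi(\tilde c_v,N_\gamma)\big]\le\Phi_o=q(\gamma).$$
The last inequality is (9) summed over the tree. This proves the theorem. ∎

**Remark 2.** The comparison used in [9], [10] states that one random flip applied before two symmetric channels gives a degradation of two independent flips. Let the flips have mean $\sqrt t$. The strengths of the two combined channels are $tH(1)$ and $tH(t)$, respectively, where
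$$H(t)=\mathbb E_0\frac{(\alpha+\beta)^2}{1+t\alpha\beta}.$$
For channels with $\alpha,\beta\in\{1,-\epsilon\}$ and $0<\epsilon<1$, direct computation gives $H'(1)>0$. The comparison therefore fails for asymmetric channels.

## IV. Side Information from an Arbitrary Channel

We pass from trees to graphs through a standard lemma; see [7], [17].

**Lemma 3.** *Fix $k$ and $j$, and let the nodes carry conditionally independent observations through a fixed channel.*

*(a) The empirical law of the radius-$k$ balls of $G$, with their labels and observations, converges in probability to that of the Galton–Watson model. The balls around $j$ uniform nodes are asymptotically independent, disjoint trees.*

*(b) Disclose all labels outside the interiors of these $j$ balls. The posterior of the remaining labels is then within $o_P(1)$, in total variation, of the product of the tree posteriors.*

Part (a) is the usual breadth-first coupling. For (b), only absent edges contribute factors beyond the tree posteriors. Up to a constant, their product at an interior node $i$ is $\exp(-d\theta x_i\sum_l x_l/n+o(1))$, and $\sum_l x_l=o_P(n)$.

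By *local BP* we mean computing $m_k$ on the radius-$k$ ball of each node $i$. Denote the result by $m_{k,i}$, and set it to zero if the ball is not a tree.

**Theorem 2.** *Let $\mu=0$, let $W$ be informative, and put $\kappa=(1-|\theta|)s(W)$. For every $d$,*
$$\limsup_{n\to\infty}\frac1n\sum_i\mathbb E\big(\mathbb E[x_i\,|\,G,y]-m_{k,i}\big)^2\le\kappa^{-1}(1-\kappa/2)^k .$$

*Proof.* By Lemma 3(a), $m_{k,i}$ is asymptotically the posterior mean given the ball, and its mean square tends to $Q_k(0)$. By Lemma 3(b), the mean square of the full posterior mean is at most $\bar Q_k(0)+o(1)$. The left side is therefore at most $\bar Q_k(0)-Q_k(0)$. Apply Theorem 1(a) conditionally on the tree. ∎

The same conclusion holds on deterministic networks.

**Corollary 1.** *On any graph with independent uniform labels, let each edge $ij$ report $x_ix_j$ through a channel with $|\alpha|\le\bar\theta<1$. Let each node have side information of strength at least $h$. If the radius-$k$ ball of a node induces a tree, then BP on that ball is within $\kappa^{-1}(1-\kappa/2)^k$ of the optimal mean square error at that node, where $\kappa=(1-\bar\theta)h$.*

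*Proof.* Given its edge outputs, the ball is a tree model with $\theta_e=\alpha_e$. Given its boundary labels, all outside observations are irrelevant. Apply Theorem 1(a). ∎

## V. High-Dimensional Features

The hidden vector $u$ couples all the nodes, so the problem is no longer local. The next lemma shows that alternately estimating $x$ and $u$ cannot stall at a positive level below $\gamma^*$.

**Lemma 4.** *The functions $Q$ and $A$ are continuous and nondecreasing on $[0,\infty)$. If $\mu>0$, then $\Gamma(Q(\gamma))/\gamma$ is strictly decreasing on $(0,\infty)$. Hence*
$$\Gamma(Q(\gamma))>\gamma\qquad\text{for }0<\gamma<\gamma^*.\tag{11}$$

*Proof.* Both functions are decreasing limits of continuous nondecreasing functions. They are therefore nondecreasing and right-continuous. By Theorem 1(a), the convergence is locally uniform for $\gamma>0$, which gives continuity.

By Theorem 1(b), with disclosure included in the channels at depth $k$, the ratio $\bar Q_k(\gamma)/\gamma$ is nonincreasing. So is $Q(\gamma)/\gamma$. Now
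$$\frac{\Gamma(Q(\gamma))}{\gamma}=\rho\mu^2\cdot\frac{Q(\gamma)}{\gamma}\cdot\frac1{1+\mu Q(\gamma)} .$$
The last two factors are positive and nonincreasing. They cannot both be constant on an interval. ∎

### A. Necessary Conditions

**Theorem 3.** *Every estimator $\hat x\in\{\pm1\}^n$ and every unit vector $w\in\mathbb R^n$ computed from $(G,y,F)$ satisfy*
$$\frac{|\langle\hat x,x\rangle|}{n}\le A(\gamma^*)+o_P(1),\qquad \frac{\langle w,x\rangle^2}{n}\le Q(\gamma^*)+o_P(1).$$

*Proof.* Let $\bar q$ be the infimum of the numbers $t$ such that $\mathbb P(\langle w,x\rangle^2>tn)\to0$ for every sequence of unit vectors $w$ computed from the data and independent randomness. Define $\bar r$ in the same way, with $(u,p)$ in place of $(x,n)$.

Suppose $\Pi$ is a projection of bounded rank computed in this way. Applying these definitions to a finite net of the unit sphere in its range gives, respectively,
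$$\|\Pi x\|^2/n\le\bar q+o_P(1),\qquad \|\Pi u\|^2/p\le\bar r+o_P(1).\tag{12}$$

The next lemma says that a few rows or columns of $F$ carry information only through such a projection.

**Lemma 5.** *Fix $C,L,\epsilon>0$. Let $D$ be a random element. Let $\xi$ and $\sigma$ be random vectors of norm at most $C$, where $\sigma$ has dimension at most $L$. Assume that $\sigma$ has entries $\pm1$, or is independent of $(D,\xi)$. Let $Z$ be an independent standard Gaussian matrix. There is a $D$-measurable projection $\Pi$, of rank bounded in terms of $C,L,\epsilon$, such that the laws of*
$$(D,\sigma,\ \sigma\xi^{\mathsf T}+Z)\qquad\text{and}\qquad(D,\sigma,\ \sigma(\Pi\xi)^{\mathsf T}+Z)$$
*are within $\epsilon$ in total variation.*

*Proof.* See Appendix A. ∎

*Step 1: bounding the labels.* Fix $\gamma>\rho\mu\bar r$, integers $k,j$, and an estimator $z\in[-M,M]^n$. Sample $j$ uniform nodes. Their averages of $z_ix_i$ and $z_i^2$ are within $O_P(j^{-1/2})$ of the averages over all nodes.

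Let $S$ be the union of their radius-$k$ balls. Its size is bounded in probability. Let $D$ consist of the sample, $G$, $y$, and the rows of $F$ outside $S$. Apply Lemma 5 with $\sigma=x_S$ and $\xi=\sqrt{\mu/n}\,u$, discarding the unlikely events that $|S|$ or $\|\xi\|$ is large. At arbitrarily small cost in total variation, the rows in $S$ may be replaced by $x_S(\Pi\xi)^{\mathsf T}+Z$.

By (12), $\|\Pi\xi\|^2\le\gamma$ with probability tending to one. The modified rows can then be simulated from $D$, $u$, and independent observations of $x_S$ through $N_\gamma$. Give the estimator all of these, together with the labels outside the interiors of the balls.

The vector $u$ and the outside rows now say nothing further about the remaining labels. By Lemma 3, the sampled labels are asymptotically conditionally independent. Their conditional means $\bar m_{k,i}$ are asymptotically independent copies of $\bar m_k$. Thus, summing over the sample,
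$$\frac1j\sum z_ix_i=\frac1j\sum z_i\bar m_{k,i}+O_P(j^{-1/2}).$$
Bound the sum on the right by Cauchy–Schwarz, or by using $|z_i|\le M$. Let $n\to\infty$, then let the total variation error vanish, and then let $j\to\infty$. In the original model we obtain
$$\frac{|\langle z,x\rangle|}{n}\le\min\Big\{\frac{\|z\|}{\sqrt n}\sqrt{\bar Q_k(\gamma)},\ \ M\,\mathbb E|\bar m_k|\Big\}+o_P(1).\tag{13}$$

For a unit vector $w$, take $z=\sqrt n\,w$ and replace the entries of magnitude above $M$ by zero. This changes $\langle z,x\rangle/n$ by at most $1/M$. Letting $M,k\to\infty$ and $\gamma\downarrow\rho\mu\bar r$ gives
$$\bar q\le Q(\rho\mu\bar r).\tag{14}$$

*Step 2: bounding the feature direction.* Fix $\eta>\mu\bar q$ and sample a set $S$ of $j$ columns. Let $D$ consist of $S$ and all other data. Apply Lemma 5 with $\sigma=u_S$ and $\xi=\sqrt{\mu/n}\,x$, discarding the event that $\|u_S\|$ is large.

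By (12), the modified columns can be simulated from $D$, $x$, and observations of $u_S$ through $N_\eta$. Given these, the entries of $u_S$ are independent. Their posterior means are independent and have mean square $\eta/(1+\eta)$.

The sampling argument of Step 1 now applies to any unit vector $w\in\mathbb R^p$. Truncating $\sqrt p\,w$ at $M$ affects at most $p/M^2$ coordinates. With high probability, the norm of $u$ on every set of that size is at most $\epsilon_M\sqrt p$, where $\epsilon_M\to0$. It follows that
$$\bar r\le\frac{\mu\bar q}{1+\mu\bar q}.\tag{15}$$

*Step 3: combining the bounds.* By (14) and (15), the number $\bar\gamma=\rho\mu\bar r$ satisfies $\bar\gamma\le\Gamma(Q(\bar\gamma))$. Hence $\bar\gamma\le\gamma^*$. The claim for $w$ follows from (14), and the claim for $\hat x$ follows from (13) with $M=1$. ∎

### B. Sufficient Conditions

**Theorem 4.** *Fix $\epsilon>0$.*

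*(a) If $W$ is informative, a polynomial-time algorithm outputs $z\in[-1,1]^n$ such that, with probability tending to one,*
$$\frac{\langle\operatorname{sign}z,x\rangle}{n}\ge A(\gamma^*)-\epsilon,\qquad \frac{\|z-x\|^2}{n}\le1-Q(\gamma^*)+\epsilon .$$
*It uses a bounded number of runs of local BP and of multiplications by $F$ or $F^{\mathsf T}$.*

*(b) If $W$ is uninformative and $\mu>0$, a randomized polynomial-time algorithm has overlap at least $A(\gamma^*)-\epsilon$ with probability at least $1-\epsilon-o(1)$.*

*Proof of (a).* For $\mu=0$, use local BP, Lemma 3 and Theorem 1(a). Assume $\mu>0$ and fix $k$. Starting from $q_0=r_0=\gamma_0=0$, define
$$q_t=Q_k(\gamma_{t-1}),\qquad r_t=\frac{\mu q_t}{1+\mu q_t},\qquad \gamma_t=\rho\mu r_t=\Gamma(q_t).$$
These sequences are nondecreasing, and $q_1>0$. Put $a_t=\sqrt{q_t-q_{t-1}}$ and $b_t=\sqrt{r_t-r_{t-1}}$.

The algorithm maintains orthonormal vectors $w_1,w_2,\dots\in\mathbb R^n$ and $v_1,v_2,\dots\in\mathbb R^p$. Let $\Pi_t$ and $\Pi'_t$ project onto the spans of the first $t$ vectors of these families. Set $f^0=0$ and $g^0=0$.

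**Algorithm 1** (round $t$).

1. Run local BP with $y$ and $g^{t-1}$, treating the latter as output of $N_{\gamma_{t-1}}$. Call the result $z^t$. Stop if $a_t=0$.
2. Obtain $w_t$ by normalizing $(I-\Pi_{t-1})z^t$, and set
$$f^t=f^{t-1}+\sqrt\mu\,a_t\Big[(I-\Pi'_{t-1})F^{\mathsf T}w_t+\sqrt{\mu p}\;a_t\sum_{s<t}b_sv_s\Big].$$
3. Obtain $v_t$ by normalizing $(I-\Pi'_{t-1})f^t$, and set
$$g^t=g^{t-1}+\sqrt{\rho\mu}\,b_t\Big[(I-\Pi_t)Fv_t+\sqrt{\rho\mu n}\;b_t\sum_{s\le t}a_sw_s\Big].$$

The analysis uses the Gaussian conditioning method of [19], [20], in an orthogonalized form similar to [21].

**Lemma 6.** *For fixed $t$, there are independent standard Gaussian vectors $\zeta_s,\zeta'_s$, independent of $(x,u,G,y)$, such that*
$$f^t=\mu q_tu+\sqrt\mu\sum_{s\le t}a_s\zeta'_s,\qquad g^t=\gamma_tx+\sqrt{\rho\mu}\sum_{s\le t}b_s\zeta_s,$$
*up to errors of norm $o_P(\sqrt n)$. Moreover, $\langle w_t,x\rangle/\sqrt n\to a_t$ and $\langle v_t,u\rangle/\sqrt p\to b_t$ in probability.*

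*Proof.* Condition on $(x,u,G,y)$ and on the matrix-vector products already computed. The restriction of $Z$ to the orthogonal complements of the previous query vectors is still standard Gaussian. Hence
$$(I-\Pi'_{t-1})Z^{\mathsf T}w_t\qquad\text{and}\qquad(I-\Pi_t)Zv_t$$
can in turn be completed to fresh standard Gaussian vectors $\zeta'_t$ and $\zeta_t$. The completions lie in spaces of bounded dimension, so they have norm $O_P(1)$.

Assume the lemma for earlier rounds. Local BP is bounded and continuous in its Gaussian inputs, and ball sizes are bounded in probability. Input errors of norm $o_P(\sqrt n)$ therefore cause output errors of the same order.

On the limiting tree, $z^1,\dots,z^t$ are posterior means given increasing information. Lemma 3(a) thus gives, for $s\le t$,
$$\langle z^s,z^t\rangle/n\to q_s,\qquad\langle z^t,x\rangle/n\to q_t .$$
Gram–Schmidt then gives $\langle w_t,x\rangle/\sqrt n\to a_t$. The sum in step 2 restores the component of $u$ removed by $\Pi'_{t-1}$. The bracket there equals $\sqrt\mu\,a_tu+\zeta'_t$, up to an error of norm $o_P(\sqrt n)$. This proves the formula for $f^t$.

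The vectors $f^s/(1+\mu q_s)$ are asymptotically the successive posterior means of $u$. The same computation, with $r_s$ in place of $q_s$, gives $\langle v_t,u\rangle/\sqrt p\to b_t$ and the formula for $g^t$. ∎

By Lemmas 3 and 6, the mean square error of $z^{t+1}$ tends to $1-Q_k(\gamma_t)$. The correlation of its signs with $x$ tends to $\mathbb E|m_k|$, evaluated at $\gamma_t$.

Since $W$ is informative, Theorem 1(a) gives $Q_k\to Q$ and $\mathbb E|m_k|\to A$, uniformly in $\gamma$. The limiting recursion $\gamma_t=\Gamma(Q(\gamma_{t-1}))$ has $\gamma_1>0$, so by (11) it increases to $\gamma^*$. Choosing $t$ large and then $k$ large proves (a).

*Proof of (b).* Put $\lambda=d\theta^2+\rho\mu^2$, and first suppose $\lambda\le1$.

All channels on the tree are now symmetric. For a symmetric channel,
$$I(c,U)=\mathbb E_0\frac{(1-c^2)\alpha^2}{1-c^2\alpha^2}\le s(U).$$
So (5) at $c=0$ gives the subadditivity $s(U\star V)\le s(U)+s(V)$ of [10]. Since $s(N_\gamma)\le\gamma$, we get $Q(\gamma)\le\gamma+d\theta^2Q(\gamma)$. As $d\theta^2<1$, this forces $\gamma^*=0$ and $A(0)=0$. There is nothing to prove in this case.

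For $\lambda>1$ we use a weak estimate to manufacture side information. The next lemma is a version of the path estimator of Lu and Sen [12], which follows Hopkins and Steurer [22]. We prove it in the form needed here.

**Lemma 7.** *If $\lambda>1$, then for every $\epsilon>0$ there are $c>0$ and a randomized polynomial-time algorithm that computes from $(G,F)$ a unit vector $w$ with $\mathbb P(|\langle w,x\rangle|\ge c\sqrt n)\ge1-\epsilon-o(1)$.*

*Proof.* See Appendix B. ∎

Mix $F$ orthogonally with two fresh Gaussian matrices. This produces feature matrices $F_1,F_2,F_3$ with independent noise and signal parameters $(1-2\delta)\mu$, $\delta\mu$, $\delta\mu$. Take $\delta$ small enough that Lemma 7 applies to $(G,F_1)$, and let $w$ be its output. Put
$$v=F_2^{\mathsf T}w/\|F_2^{\mathsf T}w\|,\qquad g=F_3v .$$
Then $g=\omega x+\zeta$, where $\zeta$ is standard Gaussian and independent of $(x,u,G,F_1,\omega)$. When Lemma 7 succeeds, $\omega^2\ge2h$ with high probability, for a constant $h>0$.

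The quantity $\|g\|^2/n-1$ estimates $\omega^2$ consistently. By rescaling $g$ and adding fresh noise, we obtain
$$\operatorname{sign}(\omega)\,hx+\sqrt h\,\zeta'',$$
up to an error of norm $o_P(\sqrt n)$. Here $\zeta''$ is standard Gaussian and independent of $(x,u,G,F_1)$. Run Algorithm 1 on $(G,F_1)$ with this vector as the output of $W=N_h$.

Part (a) applies to each of the two ideal inputs $\pm hx+\sqrt h\,\zeta''$, because the model is invariant under $(x,u)\mapsto(-x,-u)$. Thus both ideal runs succeed with high probability. The actual run stays within $o_P(\sqrt n)$ of one of them. Indeed, local BP is continuous, $\|F_1\|_{\rm op}=O_P(\sqrt n)$, and every vector that is normalized has norm of order $\sqrt n$.

The overlap achieved is therefore at least $A(\gamma^*)$ computed with $(1-2\delta)\mu$, up to an arbitrarily small loss. By (11) and the continuity of $A$, this tends to the original $A(\gamma^*)$ as $\delta\to0$. ∎

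**Corollary 2.** *For $t>0$, let $q^*(t)$ be the unique solution of $q=Q(t+\Gamma(q))$. Then*
$$\lim_{n\to\infty}\frac1n\,I(x;G,y,F)=\log2-\frac12\int_0^\infty\big(1-q^*(t)\big)\,dt .$$

*Proof.* Replace $W$ by $W\star N_t$. Uniqueness is trivial for $\mu=0$ and follows from Lemma 4 otherwise.

By Theorem 4(a), the minimum mean square error per label is at most $1-q^*(t)+o(1)$. Theorem 3, applied to the direction of the posterior mean, gives the matching lower bound. By the I-MMSE identity [24], $H(x\,|\,G,y,F)/n$ is half the integral of this error over $t$. The error is dominated by that of $N_t$ alone, which is integrable. ∎

## Appendix A: Proof of Lemma 5

Let $\Pi$ project onto the eigenvectors of $\Sigma=\mathbb E[\xi\xi^{\mathsf T}|D]$ whose eigenvalues exceed $\delta$. Its rank is at most $C^2/\delta$. If $(\sigma',\xi')$ is an independent copy of $(\sigma,\xi)$ given $D$, then
$$\mathbb E\big[\langle(I-\Pi)\xi,(I-\Pi)\xi'\rangle^2\,\big|\,D\big]=\operatorname{tr}\big((I-\Pi)\Sigma^2\big)\le\delta C^2.\tag{16}$$

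For a value $s$ of $\sigma$, let $R_s(\xi)$ be the density of $s\xi^{\mathsf T}+Z$ relative to $Z$. In $L^2$ of the Gaussian measure,
$$\langle R_s(\xi),R_s(\xi')\rangle=e^{\|s\|^2\langle\xi,\xi'\rangle}.$$
Since $\langle\xi,\Pi\xi'\rangle=\langle\Pi\xi,\Pi\xi'\rangle$, we have
$$\big\|\mathbb E[1_{\sigma=s}(R_s(\xi)-R_s(\Pi\xi))\,|\,D]\big\|_2^2=\mathbb E\Big[1_{\sigma=\sigma'=s}\big(e^{\|s\|^2\langle\xi,\xi'\rangle}-e^{\|s\|^2\langle\Pi\xi,\Pi\xi'\rangle}\big)\Big|D\Big].$$
By (16), this is $O_C(\sqrt\delta)$. Summing the $L^1$ norms over at most $2^L$ sign vectors bounds the total variation by $O_{C,L}(\delta^{1/4})$.

If $\sigma$ is independent of $(D,\xi)$, condition on it and omit the indicators. In both cases, a small $\delta$ proves the lemma. ∎

## Appendix B: Proof of Lemma 7

Introduce a *label node* for each $i$, with $s_i=x_i$, and a *feature node* for each column $a$, with $s_a=u_a$. For $e=bb'$ write $s_e=s_bs_{b'}$. Define
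$$X_{ij}=\theta\big(1_{ij\in G}-d/n\big),\quad J_{ij}=d\theta^2/n,\qquad X_{ia}=\sqrt{\mu/n}\,F_{ia},\quad J_{ia}=\mu/n .$$
Given $(x,u)$, the $X_e$ are independent with means $J_es_e$. Their variances are at most $J_{ij}(1+\theta x_ix_j)$ and $J_{ia}$, respectively.

Give the edges $ij$ length $1$ and the edges $ia$ length $1/2$. Let $\ell=\lceil3\log n/\log\lambda\rceil$. For label nodes $i,j$, let $M_{ij}$ be the sum of $\prod_eX_e$ over self-avoiding paths of length $\ell$ from $i$ to $j$.

Condition on $u$. With high probability $\max_au_a^2\le\log^2n$, and both
$$\lambda_1=d\theta^2+\mu^2\|u\|^2/n\qquad\text{and}\qquad\lambda_2=d\theta^2+\mu^2p/n$$
are $\lambda+o(1)$. Put $T=\lambda_1^\ell/n$. Summing over one node at a time gives two bounds on walks of length $t$.

- Between prescribed nodes $b,b'$, with $t>0$, the total of $\prod_eJ_e|s_e|$ is at most $C|s_bs_{b'}|\lambda_1^t/n$.
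- From a prescribed node, the total of $s_{\rm end}^2\prod_eJ_e$ is at most $C\lambda_2^t$.

*Expansion.* Expand around the conditional means:
$$x_ix_jM_{ij}=\sum_Hc_H(i,j)\chi_H,\qquad \chi_H=\prod_{e\in H}\operatorname{sign}(s_e)(X_e-J_es_e).$$
Here $c_H(i,j)$ is the sum, over the paths containing $H$, of the product of $J_e|s_e|$ on their remaining edges. It is nonnegative and does not depend on $x$.

The $\chi_H$ are orthogonal. Each $H$ is a forest, so averaging over $x$ gives $\mathbb E\chi_H^2\le\prod_{e\in H}J_e$. For $i\ne j$, we have $c_\emptyset(i,j)=(1-o(1))T$, since the weighted fraction of walks with a repeated node is $O(\ell^2\log^2n/n)$.

*Second moments.* Suppose $H$ is not a whole path. It consists of two possibly trivial segments at $i$ and $j$, and $k\ge0$ other segments. Let $t$ be their total length. There are at most $(C\ell^2)^k$ choices of order, orientation and gap lengths. The first walk bound gives
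$$c_H(i,j)\le C\,T\,(C\ell^2/n)^k\,\lambda_1^{-t}\prod_{\text{segment ends }b}|s_b| .$$
Square this bound, multiply by $\prod_{e\in H}J_e$, and sum using the second walk bound. Each of the $k$ free starting nodes contributes $\sum_bs_b^2\le Cn$. Each segment length contributes the convergent series $\sum_t(\lambda_2/\lambda_1^2)^t$. Whole paths contribute at most $C\lambda_2^\ell=o(T^2)$. Thus
$$\mathbb EM_{ij}^2\le CT^2\sum_{k\ge0}(C\ell^4/n)^k=O(T^2).\tag{17}$$

When $i$ and $j$ are also summed, a set $H$ with $k\ge1$ segments satisfies
$$\sum_{i,j}c_H(i,j)\le C\,n^2T\,(C\ell^2/n)^k\,\lambda_1^{-t}\prod_{\text{segment ends }b}|s_b| .$$
The same summation yields
$$\operatorname{Var}(x^{\mathsf T}Mx)\le C(n^2T)^2\sum_{k\ge1}(C\ell^4/n)^k=o\big((n^2T)^2\big).$$
Hence $x^{\mathsf T}Mx=(1+o_P(1))n^2T$.

*Computation.* We use color coding [23]. Color the nodes uniformly with $2\ell+1$ colors. Keep the paths whose nodes have distinct colors, and divide each term by its probability of being kept, which is at least $e^{-(2\ell+1)}$. Dynamic programming over color sets computes this unbiased estimate of $M$ in polynomial time.

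Since the coefficients $c_H$ are sums of nonnegative terms, (17) bounds the second moment of each estimated entry by $Ce^{4\ell+2}T^2$. Averaging $\lceil ne^{4\ell+2}\rceil$ colorings therefore approximates $M$ within $o_P(nT)$ in Frobenius norm.

*Rounding.* Let $\tilde M$ be this approximation and let $\zeta$ be standard Gaussian. Output $w=\tilde M\zeta/\|\tilde M\zeta\|$.

Given the data and $x$, the variable $\langle x,\tilde M\zeta\rangle$ is centered Gaussian. With high probability its standard deviation is
$$\|\tilde M^{\mathsf T}x\|\ge x^{\mathsf T}\tilde Mx/\sqrt n\ge n^{3/2}T/2 .$$
By (17), $\|\tilde M\zeta\|=O_P(nT)$. So $|\langle w,x\rangle|\ge c\sqrt n$ with probability at least $1-\epsilon-o(1)$, provided $c$ is small enough. ∎
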